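\documentclass[12pt,english]{smfart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[french,english]{babel}
\usepackage{smfthm}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Ed}{\mathcal{E}^{\dagger}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Ka}{K^{\mathrm{alg}}}
\numberwithin{equation}{section}

\title[Bounded functions on the character variety]{On bounded functions on the character variety of $\OO_F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Sur les fonctions born\'ees sur la vari\'et\'e des caract\`eres de $\OO_F$}

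\begin{abstract}
Let $F$ be a finite extension of $\Qp$ and $\XX$ the rigid variety of locally $F$-analytic characters of $\OO_F$. We prove that the functions on $\XX$ which are defined over $F$ and bounded by $1$ form the Iwasawa algebra $\OO_F[[\OO_F]]$. For $F\neq\Qp$, we determine the coefficient fields over which this remains true, and we show that a function bounded near the boundary of $\XX$ extends to $\XX$.
\end{abstract}

\begin{altabstract}
Soient $F$ une extension finie de $\Qp$ et $\XX$ la vari\'et\'e des caract\`eres localement $F$-analytiques de $\OO_F$. Les fonctions sur $\XX$ d\'efinies sur $F$ et born\'ees par $1$ forment l'alg\`ebre d'Iwasawa $\OO_F[[\OO_F]]$.
\end{altabstract}

\subjclass{11S80, 11S31, 14G22}

\begin{document}

\maketitle

Amice's theorem (\cite{Am}) identifies the locally analytic distributions on $\Zp$ with the analytic functions on the open unit disc, and the measures with the bounded functions. The second statement is the source of the integral structures of cyclotomic theory, from $p$-adic $L$-functions to Wach modules. P.~Schneider and J.~Teitelbaum extended the first statement to a finite extension $F$ of $\Qp$ in \cite{ST}. The locally $F$-analytic characters of $\OO_F$ form a rigid curve $\XX$ over $F$, whose functions are the locally $F$-analytic distributions on $\OO_F$. This curve becomes a disc over $\Cp$, but it is not a disc over $F$ unless $F=\Qp$. L.~Berger, Schneider and B.~Xie have built a theory of $(\varphi,\Gamma)$-modules on it (\cite{BSX}).

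Let $K\subset\Cp$ be the completion of an algebraic extension of $F$, and let $\Lambda_K$ be the ring of functions on $\XX$ defined over $K$ and bounded by $1$. Integrating characters against measures gives an injection $\OO_K[[\OO_F]]\to\Lambda_K$. Whether it is surjective for $K=F$ is an open question of $p$-adic Fourier theory, and is the subject of the article \cite{AB} of K.~Ardakov and Berger. They give several reformulations, one of them through the operator $\psi$, and relate the question to integer-valued polynomials. For $F=\mathbb{Q}_{p^2}$, Berger and J.~Sprang prove it equivalent to a generation property of these polynomials, which computations support (\cite{BSp}). To our knowledge, the answer was not known for any $F\neq\Qp$.

We answer the question for all $F$ and all $K$. Recall that $K$ is \emph{deeply ramified} if the differents over $\Qp$ of the finite extensions of $\Qp$ contained in $K$ have unbounded valuation.

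\begin{theo}[\ref{theo:measures}, \ref{prop:deep}]\label{theo:A}
If $K$ is not deeply ramified, in particular if $K=F$, the map $\OO_K[[\OO_F]]\to\Lambda_K$ is an isomorphism. If $K$ is deeply ramified and $F\neq\Qp$, it is not surjective.
\end{theo}

For $F=\Qp$, bounded Laurent series and Wach modules carry a great deal of information. The next result shows that their analogues on $\XX$ degenerate as soon as $F\neq\Qp$.

\begin{theo}[\ref{theo:extension}, \ref{coro:wach}]\label{theo:B}
Suppose that $F\neq\Qp$ and that $K/F$ is finite.
\begin{enumerate}
\item A function defined over $K$ and bounded on the complement of an affinoid of $\XX$ agrees, near the boundary, with an element of $\OO_K[[\OO_F]][1/p]$.
\item A finitely generated reflexive $(\varphi,\OO_F^\times)$-module over $\Lambda_K$, which is \'etale at the prime generated by a uniformizer of $K$, comes from $\OO_K$ by extension of scalars.
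\end{enumerate}
\end{theo}

We also deduce that the coefficients of the powers of the Lubin--Tate series $[a](Z)$ span the module of integer-valued polynomials on $\OO_F$ (Corollary \ref{coro:int}), and we extend the first assertion of Theorem \ref{theo:A} to several variables (Corollary \ref{coro:several}).

Our setting resembles that of B.~Schraen's work \cite{Sch} on supersingular representations of $\mathrm{GL}_2(F)$, which builds on \cite{Em} and was extended in \cite{Wu}. The Iwasawa algebra $A$ of $\OO_F$ has a flat contracting endomorphism $\phi$, and Schraen treats the spaces he studies as modules over the skew polynomial ring $A[X]_\phi$. Their $\Tor$ groups are then modules over a commutative polynomial ring. He controls the linearization $\phi^*M\to M$ of $X$ by a rigidity theorem of \cite{HMS}: the action of $\OO_F^\times$ forces a defect which vanishes generically to vanish away from the closed point. We take $M=\Lambda_K$. Once the linearization is known to be bijective, $\Tor_0^A(\OO_K,M)$ provides a map from $M$ to $A$, and this is the inverse we are looking for.

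The module $\Lambda_K$ is not known beforehand to be finitely generated, so \cite{HMS} does not apply to it. The new point is a rigidity statement for bounded functions. The Galois group permutes the characters of finite order through $\Zp^\times$. At a character $\chi$ of large order, averaging $f\in\Lambda_K$ over one well-chosen subgroup of order $p$ amounts to applying Tate's normalized trace to $f(\chi)$, and this hardly increases absolute values. The subgroup depends on $\chi$, so each average is controlled only on part of the torsion. We show that this part already detects the norm of a bounded function. The subgroups can then be treated one after another, without loss.

The first part contains what we need about $A[X]_\phi$-modules: the structure of the \'etale ones, and Schraen's argument on the action of the units. In the second part we recall the uniformization of $\XX$, study the values of bounded functions at torsion points, and prove that $\Lambda_K$ is \'etale. The theorems are deduced in the last two subsections.

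\section{$\phi$-modules over an Iwasawa algebra}

The valuation $v$ of $\Cp$ is normalized by $v(p)=1$, and $|x|=p^{-v(x)}$. The field $F$ has degree $d$, ramification index $e$, uniformizer $\varpi$ and residue field of order $q$, so that $q^e=p^d$. The field $K$ is the completion of an algebraic extension $\Ka$ of $F$. The group $\Gal_K=\Gal(\overline{\mathbb{Q}}_p/\Ka)$ acts on $\Cp$, with fixed field $K$ by the Ax--Sen--Tate theorem (\cite{Ax}).

\subsection{Linearization}

Let $U$ be a free $\Zp$-module of finite rank and $A=\OO_K[[U]]=\varprojlim_n\OO_K[U/p^nU]$ the ring of $\OO_K$-valued measures on $U$. Write $\delta_a$ for the Dirac measure at $a$, and $\nn$ for the kernel of the augmentation $A\to\OO_K$. Multiplication by $p$ on $U$ induces an injective endomorphism $\phi$ of $A$. The ring $A$ is free over $\phi^n(A)$, with basis the $\delta_a$ for $a$ in a set of representatives of $U/p^nU$. In particular $A/\phi^n(\nn)A=\OO_K[U/p^nU]$.

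Let $A[X]_\phi$ be the skew polynomial ring in which $X\mu=\phi(\mu)X$. For a left module $M$ over it, set $\phi^*M=A\otimes_{\phi,A}M$. The \emph{linearization} of $X$ is the $A$-linear map
\[
\Phi_M:\phi^*M\to M,\qquad \mu\otimes m\mapsto\mu Xm .
\]

\begin{defi}
The module $M$ is \emph{\'etale} if $\Phi_M$ is bijective. No finiteness condition is imposed.
\end{defi}

Equivalently, once representatives of $U/pU$ are chosen, every element of $M$ is uniquely of the form $\sum_a\delta_aXm_a$.

\subsection{\'Etale modules}

The group $D(M)=\Tor_0^A(\OO_K,M)=M/\nn M$ is an $\OO_K[X]$-module. Write $\overline m$ for the class of $m$ in it. The following is a form of a classical argument going back to Dwork.

\begin{prop}\label{prop:iota}
Let $M$ be \'etale. Then $X$ is bijective on $D(M)$. For each $n\geq0$ there is a unique $A$-linear map
\[
\iota_n:M\to\OO_K[U/p^nU]\otimes_{\OO_K}D(M)
\]
such that $\iota_n(X^nm)=1\otimes X^n\overline m$ for all $m\in M$. It is surjective with kernel $\phi^n(\nn)M$, and the $\iota_n$ form a projective system.
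\end{prop}

\begin{proof}
Since $\phi$ preserves the augmentation, $\OO_K\otimes_A\phi^*M=D(M)$, and $\Phi_M$ induces on this group the action of $X$. This gives the first assertion.

Iterating $\Phi_M$ gives an isomorphism $(\phi^n)^*M\to M$. In particular $X^nM$ generates $M$ over $A$, whence the uniqueness of $\iota_n$. Modulo $\phi^n(\nn)$, this isomorphism identifies $M/\phi^n(\nn)M$ with $\OO_K[U/p^nU]\otimes D(M)$ and sends $X^nm$ to $1\otimes\overline m$. Composing with the automorphism $1\otimes X^n$ gives $\iota_n$. Finally $\iota_n$ and the reduction of $\iota_{n+1}$ agree on $X^{n+1}M$, hence on $M$.
\end{proof}

\begin{coro}\label{coro:constant}
Suppose that $K/F$ is finite and that $M$ is \'etale and finitely generated over $A$. Then the $\iota_n$ define an isomorphism $M\simeq A\otimes_{\OO_K}D(M)$. It is compatible with every operator on $M$ which commutes with $X$ and is semilinear for an endomorphism of $U$.
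\end{coro}

\begin{proof}
The ring $A$ is compact, noetherian and local; let $\mathfrak m$ be its maximal ideal. The identity $\delta_{pa}-1=(\delta_a-1)(1+\delta_a+\dots+\delta_{(p-1)a})$ gives $\phi(\nn)\subset\mathfrak m\nn$, so $\phi^n(\nn)\subset\mathfrak m^{n+1}$. By compactness $M=\varprojlim M/\phi^n(\nn)M$, and $\varprojlim\iota_n$ is an isomorphism onto $A\otimes D(M)$. The compatibility can be checked for $\iota_n$ on the generating set $X^nM$, where it is clear.
\end{proof}

\subsection{The action of the units}\label{sec:units}

Here $U=\OO_F$ and $K/F$ is finite, with uniformizer $\varpi_K$ and residue field $k$. The group $\OO_F^\times$ acts on $U$, hence on $A$. By a \emph{$(\varphi,\OO_F^\times)$-module} we mean an $A[X]_\phi$-module with a semilinear action of $\OO_F^\times$ commuting with $X$. A semilinear action of the monoid $\OO_F\setminus\{0\}$, as in \cite{BSX}, gives such a structure, with $X$ the action of $p$.

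\begin{theo}[{\cite[Cor.~4.3]{HMS}; see also \cite[Cor.~8.1]{Ard}}]\label{theo:HMS}
A finitely generated torsion $k[[\OO_F]]$-module with a semilinear action of $\OO_F^\times$ has finite length.
\end{theo}

The next proof transposes that of \cite[Lemme~2.6]{Sch}.

\begin{prop}\label{prop:purity}
Suppose $d\geq2$. Let $M$ be a $(\varphi,\OO_F^\times)$-module which is finitely generated and reflexive over $A$. If $\Phi_M$ becomes bijective after localization at the prime $\varpi_KA$, then $M$ is \'etale.
\end{prop}

\begin{proof}
As $\phi$ is flat, $\phi^*M$ is reflexive. The map $\Phi_M$ is generically bijective, so it is injective and its cokernel $T$ is torsion. The ring $A$ is factorial, so the ideal $\prod_{\mathfrak p}\mathfrak p^{\,\mathrm{length}(T_{\mathfrak p})}$, where $\mathfrak p$ runs through the primes of height one, has a generator $h$. By hypothesis $\varpi_K$ does not divide $h$.

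The map $\Phi_M$ is equivariant for the diagonal action of $\OO_F^\times$ on $\phi^*M$, so the ideal $hA$ is stable under $\OO_F^\times$. By Theorem \ref{theo:HMS}, $k[[\OO_F]]/(h)$ has finite length. Since $k[[\OO_F]]$ has dimension $d\geq2$, the element $h$ is a unit. Thus $\Phi_M$ is a map between reflexive modules which is bijective in codimension one, and it is bijective.
\end{proof}

\section{Applications to the character variety}

From now on $U=\OO_F$ and $A=\OO_K[[\OO_F]]$. Fix a Lubin--Tate formal $\OO_F$-module for $\varpi$, with coordinate $Z$, group law $\oplus$, endomorphisms $[a](Z)$ and logarithm $t(Z)=Z+\cdots$. Its generic fibre is the open unit disc $\mathbf B$.

\subsection{Bounded functions}

We use the following results of \cite[\S\S2--3]{ST}.

\begin{theo}[Schneider--Teitelbaum]\label{theo:ST}
\begin{enumerate}
\item The locally $F$-analytic characters $U\to\Cp^\times$ are the $\Cp$-points of a closed analytic subgroup $\XX$, defined over $F$, of the open polydisc of all continuous characters of $U$.
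\item There is an $\Omega\in\Cp$ with $v(\Omega)=\frac1{p-1}-\frac1{e(q-1)}$ such that $G(Z)=\exp(\Omega\,t(Z))$ lies in $\OO_{\Cp}[[Z]]$, and such that the formula $\chi_z(a)=G([a](z))$ defines an isomorphism of rigid groups $z\mapsto\chi_z$ from $(\mathbf B_{\Cp},\oplus)$ to $\XX_{\Cp}$.
\item There is a character $\tau:\Gal_F\to\OO_F^\times$ such that $g(\Omega)=\tau(g)\Omega$.
\end{enumerate}
\end{theo}

We identify $z$ with $\chi_z$. The characters of finite order are locally constant, so they lie on $\XX$; they are the torsion points of $\mathbf B$. We also write $\delta_a$ for the function $\chi\mapsto\chi(a)$. The polydisc in (1) is quasi-Stein, with coordinates $\delta_{u_i}-1$ for a $\Zp$-basis $(u_i)$ of $U$. Hence the $\delta_a$ span a dense subspace of $\OO(\XX_{\Cp})$. By (3), $g\circ\chi_z=\chi_{[\tau(g)](g(z))}$, so the Galois action on $\XX$ preserves $|z|$.

Let $\Ed$ be the ring of Laurent series $f=\sum_{i\in\mathbb Z}c_iZ^i$ over $\Cp$ which converge and are bounded on some annulus $r<|z|<1$. For small $s>0$, set $w_f(s)=\min_i(v(c_i)+is)$. We have
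\begin{equation}\label{eq:norm}
\|f\|:=\sup_i|c_i|=\lim_{s\to0}p^{-w_f(s)}=\lim_{r\to1}\ \sup_{r<|z|<1}|f(z)|.
\end{equation}
If $f$ has no negative terms, this is its supremum on $\XX$.

We call $f\in\Ed$ \emph{$K$-rational} if $f(g\circ\chi)=g(f(\chi))$ for all $g\in\Gal_K$ and all $\chi$ near the boundary. A function defined over $K$ has this property. For functions on all of $\XX$ the converse holds, by the Ax--Sen--Tate theorem applied on each affinoid. For a power series $f$, rationality means that $f$ is fixed by the action
\begin{equation}\label{eq:twist}
(g*f)(Z)=f^g\bigl([\tau(g)^{-1}](Z)\bigr),
\end{equation}
where $f^g$ is obtained by applying $g$ to the coefficients. This action is semilinear, fixes $\Omega t$, and preserves $\OO_{\Cp}[[Z]]$ and the ideals $(Z^n)$.

\begin{defi}
The ring $\Lambda_K^\dagger$ consists of the $K$-rational $f\in\Ed$ with $\|f\|\leq1$, and $\Lambda_K=\Lambda_K^\dagger\cap\OO_{\Cp}[[Z]]$.
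\end{defi}

A measure $\mu\in A$ defines $\widehat\mu\in\Lambda_K$ by $\widehat\mu(\chi)=\int\chi\,d\mu$, that is
\begin{equation}\label{eq:fourier}
\widehat\mu=\int G([a](Z))\,d\mu(a)=\sum_{n\geq0}\Bigl(\int a^n\,d\mu(a)\Bigr)\frac{(\Omega t)^n}{n!}.
\end{equation}
The map $\mu\mapsto\widehat\mu$ is a ring homomorphism. It is injective, by Fourier inversion on the groups $U/p^nU$.

The endomorphism $\chi\mapsto\chi^p$ of $\XX$ is $[p]$. It is finite flat of degree $p^d$, and the inverse image of a thin enough annulus $r<|z|<1$ is an annulus of the same kind. We can therefore define operators on $\Ed$ by
\[
(\varphi f)(\chi)=f(\chi^p),\qquad(\psi f)(\chi)=p^{-d}\sum_{\xi^p=\chi}f(\xi).
\]
They preserve $K$-rationality and holomorphy on $\XX$. By \eqref{eq:norm}, $\|\varphi f\|=\|\delta_af\|=\|f\|$. Orthogonality of the characters of $U/pU$ gives
\begin{equation}\label{eq:kummer}
f=\sum_{a\in U/pU}\delta_a\,\varphi\bigl(\psi(\delta_{-a}f)\bigr),\qquad\psi\varphi=\mathrm{id},\qquad\psi(\delta_a\,\varphi f)=0\quad(a\notin pU).
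\end{equation}
Since $\widehat{\phi(\mu)}=\varphi(\widehat\mu)$, letting $X$ act by $\varphi$ makes $\Lambda_K$ and $\Lambda_K^\dagger$ into $A[X]_\phi$-modules. By \eqref{eq:kummer}, they are \'etale if they are stable under $\psi$.

\subsection{Values at points of finite order}

This subsection contains the rigidity statement for bounded functions. Recall that a point of $\mathbf B$ killed by $\varpi^m$ and not by $\varpi^{m-1}$ has valuation $1/(e(q-1)q^{m-1})$, and that $\varpi^m$ kills exactly $q^m$ points.

\begin{lemm}\label{lemm:count}
For $y\in\mathbf B(\Cp)$ and $u>0$, at most $1+2/u$ torsion points $z$ satisfy $v(z-y)\geq u$.
\end{lemm}

\begin{proof}
If $z$ and $z'$ are two such points, $z\ominus z'$ is a torsion point of valuation $v(z-z')\geq u$. The torsion points of valuation at least $u$ form the kernel of $[\varpi^m]$ for some $m\geq0$. If $m\geq1$, then $u\leq1/(e(q-1)q^{m-1})$, so $q^m\leq2/u$.
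\end{proof}

\begin{prop}\label{prop:rigid}
Let $\eta\neq1$ be a character of finite order. For every $f\in\Ed$,
\[
\limsup_{n\to\infty}\ \max_{\chi^{p^n}=\eta}|f(\chi)|=\|f\|.
\]
\end{prop}

\begin{proof}
Let $S_n$ be the set of $\chi$ with $\chi^{p^n}=\eta$. It consists of $p^{dn}$ torsion points of $\mathbf B$, all of valuation $s_n=s_0p^{-dn}$. The inequality $\leq$ follows from \eqref{eq:norm}. For the other one we may assume $f\neq0$.

Let $Y(s)$ be the finite multiset of zeros of $f$ of valuation $s$. We use two standard facts about Newton polygons (\cite{Laz}). First, Weierstrass factorization on the circle $v(z)=s$ gives
\begin{equation}\label{eq:weier}
v(f(z))=w_f(s)+\sum_{y\in Y(s)}\bigl(v(z-y)-s\bigr)\qquad\text{when }v(z)=s.
\end{equation}
Second, $w_f$ is concave and piecewise affine, and its slope drops by $\#Y(s)$ at $s$. Fix a small $s_*>0$, and let $i_*$ be the slope just to the left of $s_*$. For $0<s<s_*$ we get
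\[
w_f(s_*)-w_f(s)=i_*(s_*-s)+\sum_{s<s'<s_*}\#Y(s')\,(s'-s).
\]
The left side stays bounded as $s\to0$, so $\sum_{s'<s_*}\#Y(s')\,s'$ is finite. With $N_n=\#Y(s_n)$, the series $\sum N_np^{-dn}$ therefore converges. Since $\sum1/n$ diverges,
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\ nN_np^{-dn}=0.
\end{equation}

For $z\in S_n$, set
\[
P(z)=\sum_{y\in Y(s_n)}\min\bigl(v(z-y)-s_n,\,1\bigr),
\]
a sum of nonnegative terms. By Lemma \ref{lemm:count},
\begin{align*}
\sum_{z\in S_n}P(z)&=\sum_{y\in Y(s_n)}\int_0^1\#\{z\in S_n:\ v(z-y)\geq s_n+u\}\,du\\
&\leq N_n\bigl(1+2\ln(1+1/s_n)\bigr).
\end{align*}
The average of $P$ on $S_n$ is thus $O(nN_np^{-dn})$. By \eqref{eq:liminf}, there are points $z_n\in S_n$, for $n$ in an infinite set, such that $P(z_n)\to0$. As soon as $P(z_n)<1$, no term of $P(z_n)$ is truncated, and \eqref{eq:weier} reads $v(f(z_n))=w_f(s_n)+P(z_n)$. Hence $|f(z_n)|\to\|f\|$.
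\end{proof}

\begin{coro}\label{coro:torsion}
The supremum of a bounded analytic function on $\XX_{\Cp}$ equals its supremum on the characters of finite order.
\end{coro}

\subsection{Traces in the cyclotomic tower}

Let $K_n$ be the completion of $\Ka(\mu_{p^n})$. For $K/F$ finite, the next lemma is due to Tate (\cite[\S3.1]{Tate}). We include a proof in the generality we need.

\begin{lemm}\label{lemm:trace}
Suppose that $K$ is not deeply ramified. Then $[K_{n+1}:K_n]=p$ for $n$ large, and there are real numbers $\gamma_n$ tending to $1$ such that
\[
\bigl|p^{-1}\Tr_{K_{n+1}/K_n}(x)\bigr|\leq\gamma_n|x|\qquad(x\in K_{n+1}).
\]
Moreover, no $K_n$ is deeply ramified.
\end{lemm}

\begin{proof}
Let $L$ run through the finite extensions of $\Qp$ contained in $\Ka$. Put $L_n=L(\mu_{p^n})$, $Q_n=\Qp(\mu_{p^n})$ and $\Delta_n(L)=v(\dd_{L_n/Q_n})$, where $\dd$ denotes the different.

By transitivity of the different, $\Delta_n(L)$ is nondecreasing in $L$. It is nonincreasing in $n$. Indeed, write $\OO_{L_n}=\OO_{Q_n}[x]$, and let $R$ and $R_1$ be the minimal polynomials of $x$ over $Q_n$ and $Q_{n+1}$. Then $\dd_{L_{n+1}/Q_{n+1}}$ divides $R_1'(x)$, which divides the generator $R'(x)$ of $\dd_{L_n/Q_n}$. By hypothesis $\Delta_0(L)$ is bounded. So the numbers $\Delta_n=\sup_L\Delta_n(L)$ are finite, which gives the last assertion. They form a nonincreasing sequence, which converges. Thus $\epsilon_n=\Delta_n-\Delta_{n+1}+p^{-n}$ tends to $0$.

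For $n\geq1$ we have $v(\dd_{Q_{n+1}/Q_n})=1$. Hence, for fixed $n\geq1$ and all large enough $L$,
\[
v(\dd_{L_{n+1}/L_n})=1+\Delta_{n+1}(L)-\Delta_n(L)\geq1-\epsilon_n.
\]
If $\epsilon_n<1$, then $L_{n+1}\neq L_n$ for these $L$, and so $[K_{n+1}:K_n]=p$.

For fractional ideals $\mathfrak b$ of $L_{n+1}$ and $\mathfrak a$ of $L_n$, the inclusion $\Tr(\mathfrak b)\subset\mathfrak a$ is equivalent to $\mathfrak b\,\dd_{L_{n+1}/L_n}\subset\mathfrak a\OO_{L_{n+1}}$ (\cite[III, Prop.~7]{Se}). A uniformizer of $L_n$ has valuation at most $p^{1-n}$. Therefore
\[
v(\Tr\,x)\geq v(x)+1-\epsilon_n-p^{1-n}\qquad(x\in L_{n+1}).
\]
The union of the $L_{n+1}$ is dense in $K_{n+1}$, so we may take $\gamma_n=p^{\epsilon_n+p^{1-n}}$.
\end{proof}

\subsection{The unit ball is \'etale}

For a character $\eta$ of order $p$ and $f\in\Ed$, set
\[
(R_\eta f)(\chi)=\frac1p\sum_{j=0}^{p-1}f(\chi\eta^j).
\]
Translation by $\eta$ preserves $|z|$ near the boundary, so $R_\eta f\in\Ed$. The group generated by $\eta$ is stable under $\Gal_K$, so $R_\eta$ preserves $K$-rationality.

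\begin{prop}\label{prop:average}
Suppose that $K$ is not deeply ramified. If $f\in\Ed$ is $K$-rational, then $\|R_\eta f\|\leq\|f\|$.
\end{prop}

\begin{proof}
Let $n$ be large and $\chi^{p^n}=\eta$. Then $\chi$ takes its values in $\mu_{p^{n+1}}$, so $f(\chi)\in K_{n+1}$ by rationality and the Ax--Sen--Tate theorem. By Lemma \ref{lemm:trace}, the elements of $\Gal(K_{n+1}/K_n)$ act on $\mu_{p^{n+1}}$ as the powers $1+jp^n$, for $0\leq j\leq p-1$. The conjugates of $\chi$ over $K_n$ are thus exactly the $\chi\eta^j$, and
\[
(R_\eta f)(\chi)=p^{-1}\Tr_{K_{n+1}/K_n}\bigl(f(\chi)\bigr).
\]
It follows that $|(R_\eta f)(\chi)|\leq\gamma_n|f(\chi)|$. We take the maximum over $\chi$ and the upper limit over $n$, and apply Proposition \ref{prop:rigid} to $R_\eta f$ and to $f$.
\end{proof}

\begin{coro}\label{coro:etale}
If $K$ is not deeply ramified, $\Lambda_K$ and $\Lambda_K^\dagger$ are stable under $\psi$. They are \'etale $A[X]_\phi$-modules.
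\end{coro}

\begin{proof}
If $\eta_1,\dots,\eta_d$ is a basis of the group of characters of $U/pU$, then $\varphi\psi=R_{\eta_1}\cdots R_{\eta_d}$. Applying Proposition \ref{prop:average} $d$ times gives $\|\psi f\|=\|\varphi\psi f\|\leq\|f\|$ for $K$-rational $f$. We conclude by \eqref{eq:kummer}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:A}}

\begin{theo}\label{theo:measures}
If $K$ is not deeply ramified, the map $A\to\Lambda_K$ is an isomorphism.
\end{theo}

\begin{proof}
It remains to prove surjectivity. Evaluation at the trivial character factors through a linear form $\lambda:D(\Lambda_K)\to\OO_K$, which satisfies $\lambda\circ X=\lambda$. Let $f\in\Lambda_K$. By Corollary \ref{coro:etale} and Proposition \ref{prop:iota}, the elements $(1\otimes\lambda)(\iota_nf)\in\OO_K[U/p^nU]$ define a measure $\mu\in A$.

Write $f=\sum_{a\in U/p^nU}\delta_a\,\varphi^n(f_a)$ with $f_a\in\Lambda_K$. Then $\mu(a+p^nU)=f_a(1)$. If $\chi^{p^n}=1$, we obtain
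\[
f(\chi)=\sum_a\chi(a)f_a(1)=\widehat\mu(\chi).
\]
The bounded function $f-\widehat\mu$ thus vanishes at every character of finite order. It is zero by Corollary \ref{coro:torsion}.
\end{proof}

For the converse we use the following result of Coates and Greenberg (\cite[\S2]{CG}). If $K$ is deeply ramified, its valuation is not discrete, and for every finite extension $L/\Ka$ the trace maps the maximal ideal of $\OO_L$ onto that of $\OO_{\Ka}$. In particular, for every $\epsilon>0$ there is an $\alpha\in L$ of trace $1$ with $|\alpha|\leq1+\epsilon$.

\begin{prop}\label{prop:deep}
If $F\neq\Qp$ and $K$ is deeply ramified, the map $A\to\Lambda_K$ is not surjective.
\end{prop}

\begin{proof}
We have $|\Omega|<1$ because $F\neq\Qp$. Choose real numbers $|\Omega|=B_1<B_2<\cdots$ with limit $B<1$. For $f\in\Cp[[Z]]$, let $\|f\|_n$ be the largest absolute value of the coefficients of $1,Z,\dots,Z^n$. The action \eqref{eq:twist} preserves these seminorms.

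We construct $m_n\in\Ka$, with $m_1=1$, such that $f_n=\sum_{j=1}^nm_j(\Omega t)^j$ satisfies $\|f_n\|_n\leq B_n$. This holds for $n=1$. Suppose that $f_{n-1}$ is constructed. Since $(\Omega t)^n=\Omega^nZ^n+\cdots$ and $\overline{\mathbb Q}_p$ is dense in $\Cp$, there is a $c\in\overline{\mathbb Q}_p$ with
\[
\|f_{n-1}+c\,(\Omega t)^n\|_n\leq B_{n-1}.
\]
By \eqref{eq:twist}, the same bound holds for every conjugate of $c$ over $\Ka$. Let $L/\Ka$ be a finite Galois extension containing $c$, and take $\alpha\in L$ of trace $1$ with $|\alpha|\leq B_n/B_{n-1}$. With $m_n=\Tr(\alpha c)$, we have
\[
f_n=\sum_{g\in\Gal(L/\Ka)}g(\alpha)\bigl(f_{n-1}+g(c)(\Omega t)^n\bigr),
\]
so $\|f_n\|_n\leq B_n$.

The series $f=\sum_{j\geq1}m_j(\Omega t)^j$ is fixed by $\Gal_K$, and $\|f\|\leq B$. Choose $b\in K$ with $1<|b|\leq1/B$. Then $bf\in\Lambda_K$, and its coefficient of $Z$ is $b\Omega$. By \eqref{eq:fourier}, the coefficient of $Z$ in $\widehat\mu$ has absolute value at most $|\Omega|$ for every $\mu\in A$.
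\end{proof}

Write $[a](Z)^i=\sum_j\sigma_{i,j}(a)Z^j$. Since $[a](Z)=t^{-1}(a\,t(Z))$, each $\sigma_{i,j}$ is a polynomial over $F$, and it maps $\OO_F$ to $\OO_F$. De Shalit and Iceland showed that the coefficients of $[a](Z)$ generate the integer-valued polynomials as an algebra (\cite{dSI}). The linear statement below, and its link with the ring $\Lambda_F$, come from \cite{AB} and \cite{BSp}.

\begin{coro}\label{coro:int}
The $\sigma_{i,j}$ span the $\OO_F$-module of polynomials over $F$ which map $\OO_F$ to $\OO_F$.
\end{coro}

\begin{proof}
Let $\mathcal P$ be their span. It contains the $\sigma_{j,j}=a^j$ and consists of integer-valued polynomials, so it has an $\OO_F$-basis with one element in each degree. Let $\ell:F[a]\to F$ be a coordinate form for this basis. Applying $\ell$ to each coefficient of $G([a](Z))$ gives the series
\[
f=\sum_n\ell(a^n)\frac{(\Omega t)^n}{n!}.
\]
It lies in $\OO_{\Cp}[[Z]]$, because $G$ does and $\ell(\sigma_{i,j})\in\OO_F$. It is fixed by $\Gal_F$. By Theorem \ref{theo:measures} and \eqref{eq:fourier}, $\ell$ is integration against an $\OO_F$-valued measure. So every integer-valued polynomial has its coordinates in $\OO_F$.
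\end{proof}

\begin{coro}\label{coro:several}
If $K$ is not deeply ramified and $m\geq1$, the functions on $\XX^m$ defined over $K$ and bounded by $1$ form the ring $\OO_K[[\OO_F^m]]$.
\end{coro}

\begin{proof}
Let $f$ be such a function, and let $\psi_i$ be the operator $\psi$ in the $i$-th variable. If the other variables are set equal to characters of order dividing $p^n$, then $f$ becomes an element of $\Lambda_{K_n}$. By Lemma \ref{lemm:trace} and Corollary \ref{coro:etale}, $|\psi_if|\leq1$ at all these points. Corollary \ref{coro:torsion}, applied to one variable at a time, gives $|\psi_if|\leq1$ everywhere.

Our ring is therefore stable under $\psi_1\cdots\psi_m$, and it is \'etale for $U=\OO_F^m$. The proof of Theorem \ref{theo:measures} now applies, with Corollary \ref{coro:torsion} used again in each variable.
\end{proof}

\subsection{Proof of Theorem \ref{theo:B}}

Let $\omega=t'(Z)\,dZ$ be the invariant differential. Recall that $t'(Z)$ is a unit of $\OO_F[[Z]]$. For $f\in\Ed$, set $\rho(f)=\res(f\omega)$, so that $|\rho(f)|\leq\|f\|$.

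\begin{lemm}\label{lemm:res}
For $f\in\Ed$, we have $\rho(f)=p^{d-1}\rho(\psi f)$.
\end{lemm}

\begin{proof}
Let $\theta$ be either $Z\oplus z_0$, with $z_0$ a torsion point, or $[p](Z)$. A form on an open annulus is the sum of a multiple of $dZ/Z$ and an exact form. So pullback by $\theta$ multiplies residues by $\res(d\theta/\theta)$, which is the number of zeros of $\theta$ in $\mathbf B$. This number is $1$ in the first case and $p^d$ in the second.

As $\omega$ is invariant under translations, $\rho$ is invariant under translation by torsion points. Hence $\rho(f)=\rho(\varphi\psi f)$. As $[p]^*\omega=p\,\omega$, we have $p\,\rho(\varphi h)=p^d\rho(h)$ for all $h\in\Ed$. We take $h=\psi f$.
\end{proof}

\begin{theo}\label{theo:extension}
If $F\neq\Qp$ and $K$ is not deeply ramified, then $\Lambda_K^\dagger=\OO_K[[\OO_F]]$.
\end{theo}

\begin{proof}
Let $f\in\Lambda_K^\dagger$. By Lemma \ref{lemm:res} and Corollary \ref{coro:etale},
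\[
|\rho(f)|=|p|^{n(d-1)}\,|\rho(\psi^nf)|\leq|p|^{n(d-1)}\qquad\text{for all }n.
\]
Since $d\geq2$, we get $\rho(f)=0$. The same applies to $\delta_af$ for every $a\in U$.

The linear form $h\mapsto\res(hf\omega)$ is continuous on $\OO(\XX_{\Cp})$, and the $\delta_a$ span a dense subspace, so this form is zero. Taking $h=Z^i/t'(Z)$ for $i\geq0$ shows that $f$ has no negative terms. Thus $f\in\Lambda_K$, and Theorem \ref{theo:measures} concludes.
\end{proof}

Every affinoid of $\XX$ lies in a disc $|z|\leq r<1$. A function as in Theorem \ref{theo:B}~(1) therefore defines an element of $\Lambda_K^\dagger[1/p]$, and that assertion follows. The second one is the following statement.

\begin{coro}\label{coro:wach}
Suppose that $F\neq\Qp$ and that $K/F$ is finite. Let $M$ be a finitely generated reflexive $(\varphi,\OO_F^\times)$-module over $\Lambda_K$ such that $\Phi_M$ is bijective after localization at $\varpi_K\Lambda_K$. Then $M\simeq\Lambda_K\otimes_{\OO_K}D(M)$, compatibly with $\varphi$ and $\OO_F^\times$.
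\end{coro}

\begin{proof}
By Theorem \ref{theo:measures}, $\Lambda_K=A$. The module $M$ is \'etale by Proposition \ref{prop:purity}, and Corollary \ref{coro:constant} applies.
\end{proof}

\begin{rema}
For $F=\Qp$, the Wach modules of \cite{Ber} which are stable under $\varphi$ satisfy the hypotheses on $M$, and they are in general not of this form. For $F\neq\Qp$, the monoid $p^{\mathbb N}\OO_F^\times$ acts on $D(M)$ through commuting operators. So finitely generated modules over the bounded rings of $\XX$, \'etale in the above sense, carry only abelian information.
\end{rema}

\end{document}
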